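\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\newcounter{sat}
\newtheorem{thm}[sat]{Theorem}
\newtheorem{lem}[sat]{Lemma}
\newtheorem{cor}[sat]{Corollary}
\newtheorem{pro}[sat]{Proposition}
\theoremstyle{definition}
\newtheorem{dfi}[sat]{Definition}
\newtheorem{exa}[sat]{Example}
\newtheorem{rem}[sat]{Remark}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Se}{\mathsf S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}

\title{Secondary traces, and Mumford's formula for dg categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

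\begin{document}
\begin{abstract}
To each autoequivalence of a smooth and proper dg category over a smooth projective base of characteristic zero we attach a cohomology class, read off from the traces of its powers. For the Serre functor this class is shown to be twelve times an explicit combination of the Chern classes of Hochschild homology. For families of curves the statement is Mumford's formula $\kappa_1=12\lambda_1$. As an application, Noether's formula is deduced for noncommutative K3 surfaces which move in a complete family with numerically nontrivial Hodge line bundle.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Mumford's formula.}
Let $\pi:X\to B$ be a smooth projective family of varieties of dimension $d$ in characteristic zero, with relative canonical bundle $\omega$ and relative tangent bundle $T_\pi$. The Grothendieck--Riemann--Roch theorem implies
\begin{equation}\label{eq:classical}
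\pi_*\bigl(c_1(\omega)\,c_d(T_\pi)\bigr)=12\sum_{p,q}(-1)^{p+q}\,p\,c_1(R^q\pi_*\Omega^p_\pi).
\end{equation}
For curves this is Mumford's formula \cite{Mum}. For Calabi--Yau varieties it underlies the genus one anomaly equation of \cite{BCOV}, and it restricts their complete families \cite{FL}. The number twelve comes from the Todd class.

Many categories behave like $\Perf(X)$ without being of this form, for instance semiorthogonal components of varieties and their noncommutative deformations. They have no tangent bundle. The Riemann--Roch and Lefschetz theorems known for them \cite{Shk,Pol} are identities between traces, in which no Todd class appears.

Such a category $\C$ does have a Serre functor $\Se$, and each power of $\Se$ has a trace, the Hochschild complex $\HH(\C,\Se^n)$. The general tool for computing traces is additivity, established for triangles in \cite{May,GPS} and for homotopy colimits over finite EI-categories in \cite{Gal}. It requires an endomorphism compatible with a decomposition of the object. But the Serre functor preserves a semiorthogonal decomposition only if that decomposition is orthogonal.

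\subsection{The class of the Serre functor.}
Our main result is that \eqref{eq:classical} nevertheless holds for every smooth and proper dg category $\C$ over a smooth projective variety $B$ of characteristic zero. Set
\[
\lambda(\C)=\sum_{i>0}(-1)^i\,i\,c_1\bigl(\HH_i(\C)\bigr)\in H^1(B,\Omega^1_B).
\]
We prove in Theorem~\ref{thm:main} that the series
\begin{equation}\label{eq:series}
\sum_{n\geq1}c_1\bigl(\HH(\C,\Se^n)\bigr)\,\frac{t^n}{n}
\end{equation}
is a rational function of $t$, and that its value at $t=\infty$ is $-12\lambda(\C)$. For $\C=\Perf(X)$ this is \eqref{eq:classical}. If $\Se^m$ is the tensor product with a shift of a line bundle $L$ on $B$, it becomes
\[
\chi\,c_1(L)=12\,m\,\lambda(\C),
\]
where $\chi$ is the Euler characteristic of Hochschild homology. In particular, the fibers of a family of noncommutative K3 surfaces with $c_1(L)\neq0$ have $\chi=24$.

The proof takes the trace twice. The resulting secondary trace \cite{TV,BZN,HSS} is the value of a field theory on a framed torus, and we study it over a square-zero extension of $B$. The value of \eqref{eq:series} at infinity turns out to be its monodromy under a full rotation of the framing. In the mapping class group of a torus with one boundary component, this rotation is a product of twelve Dehn twists. Each twist contributes $\lambda(\C)$, as we show using the additivity of twisted traces.

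The idea that this relation produces a factor of twelve in Calabi--Yau field theories is not new; compare the ``$1/12$-axiom'' of \cite{LS}. The Calabi--Yau case of our formula is what one expects from Costello's construction of genus one invariants \cite{Cos}. That construction needs a Calabi--Yau structure, and we know of no earlier statement for general $\C$.

Two limitations should be stated. We use the cobordism hypothesis in dimension two, quoted from \cite{Lur}, where its proof is given as a detailed sketch. And we do not settle Noether's formula for a single noncommutative K3 surface: our argument needs a complete family.

\subsection{Outline of the paper.}
Section~\ref{sec:conv} collects the results we quote, and section~\ref{sec:sphere} introduces the square-zero extensions. In section~\ref{sec:class} we define the class of an autoequivalence and express it as a monodromy. Dehn twists are treated in section~\ref{sec:dehn}. The main theorem is proved in section~\ref{sec:serre} and applied to Calabi--Yau categories in section~\ref{sec:cy}. A lemma on filtrations is left to appendix~\ref{sec:app}.

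\section{Conventions and preliminaries}\label{sec:conv}

\subsection{}
Throughout, $k$ is a field of characteristic zero, $B$ is a connected smooth projective $k$-scheme, and $\Omega=\Omega^1_{B/k}$. First Chern classes lie in $H^1(B,\Omega)$. Complexes are indexed homologically. For a derived $k$-scheme $Y$ we write $D(Y)$ and $\Perf(Y)$ for the $\infty$-categories of quasi-coherent and of perfect complexes, and $\Gamma(Y)$ for the space of endomorphisms of $\OO_Y$. Size issues are dealt with by enlarging the universe.

The symbol $\pm$ denotes a sign which depends only on conventions, such as the orientations of spheres. It never depends on $k$, on $B$, or on the objects considered. The one sign that matters will be determined from an example.

\subsection{}
If $M$ is a perfect complex, a morphism $u:M\otimes U\to M\otimes V$ has a twisted trace $\tr(u):U\to V$. We need the following form of additivity.

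\begin{lem}\label{lem:add}
Suppose that $M$ has a finite filtration by perfect complexes and that $u$ is a morphism of filtered objects. Then $\tr(u)=\sum_i\tr(\gr^iu)$.
\end{lem}
\begin{proof}
For a filtration with two steps this is the main theorem of \cite{Gal}, applied to the span whose homotopy colimit is the cofiber. The general case follows by induction.
\end{proof}

\subsection{}\label{par:families}
A \emph{family} is a smooth and proper $\Perf(B)$-linear dg category $\C$. An endofunctor $\Phi$ of $\C$, always assumed exact and linear, has a trace $\HH(\C,\Phi)\in\Perf(B)$. We write
\[
E=\HH(\C)=\HH(\C,1),
\]
and denote by $\HH_i$ the homology sheaves of $E$ and by $\chi$ its rank. The circle action on $E$ gives Connes' operator $\beta:E[1]\to E$.

The complex $E$ is self-dual. Indeed, $\HH$ is symmetric monoidal, $\C^{\mathrm{op}}$ is the dual of $\C$, and $\HH(\C^{\mathrm{op}})\simeq\HH(\C)$. The degeneration theorem of Kaledin, in its relative form \cite{Mat}, gives the following.

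\begin{thm}\label{thm:deg}
The sheaves $\HH_i$ are locally free, and $\beta$ induces zero on them.
\end{thm}

In particular $\HH_{-i}\cong\HH_i^\vee$, so that
\begin{equation}\label{eq:lambda}
2\lambda(\C)=\sum_{i\in\Z}(-1)^i\,i\,c_1(\HH_i).
\end{equation}

\subsection{}\label{par:tft}
We use the cobordism hypothesis in the following form.

\begin{thm}[{\cite[2.4.6, 2.4.10, 2.4.18]{Lur}}]\label{thm:ch}
Let $\mathbf C$ be a symmetric monoidal $(\infty,2)$-category and $\X$ the space of its fully dualizable objects. Then $O(2)$ acts on $\X$. Consider the bordism $(\infty,2)$-category of manifolds $M$ of dimension at most two, equipped with an equivariant map from the frame bundle of $TM\oplus\R^{2-\dim M}$ to $\X$. There is a symmetric monoidal functor $Z$ from this category to $\mathbf C$ which takes a framed point to its image in $\X$. The action and $Z$ are natural in $\mathbf C$.
\end{thm}

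We apply this to presentable $D(Y)$-module categories, and write $\X(Y)$ for the resulting space. A family $\C$ defines a point of $\X(B)$ by Ind-completion, and an autoequivalence of $\C$ defines a loop at that point.

A framing $\sigma$ of $M$ and a \emph{label} $f:M\to\X(Y)$ determine an equivariant map as in the theorem, hence a value $Z(M,\sigma,f)$. For a closed surface this is a point of $\Gamma(Y)$. Circles always carry the product framing, which we omit from the notation. The following properties hold in families.
\begin{enumerate}[label=(Z\arabic*)]
\item\label{z:bc} $Z$ and the action of $O(2)$ commute with base change in $Y$.
\item\label{z:rot} Rotating $\sigma$ by $\theta\in SO(2)$ has the same effect on $Z$ as acting on the label by $\theta^{\pm1}$. The loop $\theta\mapsto\theta\cdot\C$ is the Serre functor or its inverse \cite[4.2.3--4.2.5]{Lur}.
\item\label{z:tr} The value of $Z$ on a mapping torus is the trace of the monodromy. Thus a circle with constant label $\C$ has value $E$. Rotation of this circle induces the usual circle action on $E$ \cite[2.14]{HSS}.
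\end{enumerate}
The first part of \ref{z:tr} holds in the bordism category itself, and $Z$ preserves traces. We also use that the trace of the monodromy, as a map from the free loop space of $\Perf(Y)^\simeq$ to $\Gamma(Y)$, is invariant under rotation of loops \cite{TV}.

\subsection{}\label{par:mcg}
Let $T=\R^2/\Z^2$, with its standard framing $\sigma$, and fix a closed round disk $D$ inside the open unit square. Let $G$ be the group of diffeomorphisms of $T$ which are the identity on $D$. Let $t_a,t_b,t_\partial\in\pi_0G$ be the Dehn twists about the circles $y=0$, $x=0$, and a curve parallel to $\partial D$. Then
\[
t_at_bt_a=t_bt_at_b,\qquad (t_at_b)^6=t_\partial
\]
by \cite[3.11, 4.12]{FM}. Hence every homomorphism $z$ from $\pi_0G$ to an abelian group satisfies
\begin{equation}\label{eq:twelve}
z(t_\partial)=12\,z(t_a).
\end{equation}

\section{Infinitesimal spheres}\label{sec:sphere}

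For $j=1,2$ let $B[j]$ be the derived scheme with structure sheaf $\OO_B\oplus\Omega[j]$. It contains $B$ and has a projection $r$ to $B$. Let $K_j$ be the space of retractions of $B[j]$ onto $B$, pointed by $r$. Retractions are derivations, so
\[
K_j\simeq\Map(\Omega,\Omega[j]).
\]
It follows that $\Map_*(S^j,K_j)$ is \emph{discrete}, with set of components $\End(\Omega)$. Let $\xi_j:S^j\to K_j$ correspond to the identity. We abbreviate
\[
W=B[1],\qquad Y=B[2],\qquad K=K_2,\qquad \xi=\xi_2 .
\]
Note that $\pi_0\Gamma(W)=H^0(B,\OO)\oplus H^1(B,\Omega)$, that $\pi_1\Gamma(Y)=H^1(B,\Omega)$, and that $\pi_1\Gamma(B)=0$.

A linear map $\Omega[1]\to\Omega[2]$ induces a morphism $Y\to W$ over and under $B$. Let $y\mapsto h_y$ be the loop of such morphisms corresponding to $1\in\pi_1\Map(\Omega[1],\Omega[2])$. Here $h_0$ is the composite $Y\to B\to W$. Derivations are natural in the module, so for a suitable identification $S^2=S^1\wedge S^1$ we have
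\begin{equation}\label{eq:smash}
\xi(x,y)=\xi_1(x)\circ h_y .
\end{equation}

Let $M\in\Perf(B)$. The endomorphisms of $r^*M$ on $B[j]$ form the square-zero extension of $\End(M)$ by $\Hom(M,M\otimes\Omega[j])$. Pulling $M$ back along $\xi_j$ gives a $j$-sphere in $\Perf(B[j])^\simeq$ which is constant over $B$. Its class is therefore a morphism
\[
a(M):M[1]\to M\otimes\Omega[2].
\]
This is the derivative of the map classifying $M$, that is, the Atiyah class up to sign \cite[appendix~A]{STV}. It is a natural transformation of exact functors, and
\begin{equation}\label{eq:atiyah}
\tr a(M)=\pm c_1(M).
\end{equation}

Finally, let $p:T\to S^2$ collapse the complement of the interior of $D$. Relative to the two coordinate circles, $p$ is homotopic to the quotient map onto $S^1\wedge S^1$. Set $f=\xi p:T\to K$. A point $\C$ of $\X(B)$ then defines a label
\[
f_\C:T\to\X(Y),\qquad q\mapsto f(q)^*\C .
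\]

\section{The class of an autoequivalence}\label{sec:class}

The map $\C\mapsto Z(T,\sigma,f_\C)$ from $\X(B)$ to $\Gamma(Y)$ induces on fundamental groups a homomorphism
\[
\Phi\longmapsto z(\Phi)\in H^1(B,\Omega)
\]
on the group of autoequivalences of $\C$. We will compute it in terms of the traces of the powers of $\Phi$.

Set $\Ch(\C)=Z(S^1,\xi_1^*\C)\in\Perf(W)$. By \ref{z:tr} this is the restriction to $W$ of the categorified Chern character of \cite{TV,HSS}. An autoequivalence $\Phi$ induces an automorphism $\phi$ of $\Ch(\C)$. The next lemma is a relative form of the Lefschetz formula of \cite{Pol}.

\begin{lem}\label{lem:lef}
For $n\in\Z$, the component of $\tr(\phi^n)\in\pi_0\Gamma(W)$ in $H^1(B,\Omega)$ is $\pm c_1(\HH(\C,\Phi^n))$.
\end{lem}
\begin{proof}
By \cite{HSS}, $\Ch$ is a symmetric monoidal functor on the category of families and all their functors. It takes an endomorphism $M\in\Perf(B)$ of the unit to the trace of the monodromy of $\xi_1^*M$. By \eqref{eq:atiyah} that trace is $\operatorname{rk}M\pm c_1(M)$. Every family is dualizable, and symmetric monoidal functors preserve traces. Take $M=\HH(\C,\Phi^n)$.
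\end{proof}

Call a sequence $(a_n)_{n\in\Z}$ in a $k$-vector space \emph{recurrent} if the linear map $x^n\mapsto a_n$ on $k[x^{\pm1}]$ vanishes on a nonzero ideal. Such a sequence is determined by its terms with $n\geq1$. More precisely, $\sum_{n\ge1}a_nt^n$ is a rational function with value $-a_0$ at infinity. To see this, multiply $\sum_{n\in\Z}a_nt^n$ by a nonzero polynomial which kills it: the series $\sum_{n\geq1}a_nt^n$ and $-\sum_{n\leq0}a_nt^n$ are then seen to be expansions of the same rational function.

\begin{pro}\label{pro:class}
There is a unique recurrent sequence $(a_n)$ in $H^1(B,\Omega)$ such that
\[
n\,a_n=c_1\bigl(\HH(\C,\Phi^n)\bigr)\qquad\text{for all }n\in\Z .
\]
It satisfies $a_0=\pm z(\Phi)$.
\end{pro}
\begin{proof}
Uniqueness was just explained. For existence, let $u\mapsto F_u$ be the loop in $\Perf(W)^\simeq$ given by $\phi$. Consider the local system
\[
\G:(u,y)\longmapsto h_y^*F_u
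\]
on $S^1\times S^1$ with values in $\Perf(Y)$. Translation around a loop $v\in\Z^2$ is an automorphism $\mu(v)$ of $\G$, and $\mu$ is a homomorphism. Write $v_1,v_2$ for the standard basis, and set $x=\mu(v_1)$ and $\epsilon=\mu(v_2)-1$.

The ring $\pi_0\End(\G)$ is finite-dimensional over $k$, because $B$ is projective. In it we have $\epsilon^2=0$. Indeed, the restriction of $\G$ to $B$ does not depend on $y$, so $\epsilon\otimes\OO_B=0$. Thus $\epsilon$ factors through $\G\otimes I\to\G$, where $I=\Omega[2]$ is the ideal of $B$ in $Y$. And $\epsilon\otimes I=0$, since $I$ is an $\OO_B$-module.

The trace of an endomorphism $g$ of $\G$ is a map $S^1\times S^1\to\Gamma(Y)$. Let $\langle g,v\rangle\in H^1(B,\Omega)$ be the image of $v$ under the induced map on fundamental groups. It is $k$-linear in $g$ and additive in $v$. We have the following four identities.
\begin{enumerate}
\item $\langle x^n,v_1\rangle=0$. On the circle $y=0$ everything is pulled back from $B$, and $\pi_1\Gamma(B)=0$.
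\item $\langle x^n,v_2\rangle=\pm c_1(\HH(\C,\Phi^n))$. This is the class of the loop $h_y^*\tr(\phi^n)$, which by the choice of $h$ is, up to sign, the component computed in Lemma~\ref{lem:lef}.
\item $\langle\mu(v),v\rangle=0$ for primitive $v$. This is the rotation invariance of the trace of the monodromy.
\item $\langle\epsilon,v_1\rangle=z(\Phi)$. By \eqref{eq:smash}, \ref{z:bc} and \ref{z:tr}, $Z(T,\sigma,f_\C)$ is the trace of the monodromy of $y\mapsto h_y^*\Ch(\C)$, naturally in $\C$. Hence $z(\Phi)=\langle1+\epsilon,v_1\rangle$, and (1) applies.
\end{enumerate}
Apply (3) to $v=(n,j)$ for $j=1$ and $j=-1$. Then $\mu(v)=x^n(1+j\epsilon)$, and using (1) we get
\[
j\bigl(n\langle x^n\epsilon,v_1\rangle+\langle x^n,v_2\rangle\bigr)+\langle x^n\epsilon,v_2\rangle=0 .
\]
Subtracting the two equations gives $n\langle x^n\epsilon,v_1\rangle=-\langle x^n,v_2\rangle$. The sequence $\langle x^n\epsilon,v_1\rangle$ is recurrent, as $x$ is algebraic over $k$. By (2) and (4) it has the required properties, up to a universal sign.
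\end{proof}

\begin{dfi}
The \emph{class} of $\Phi$ is $c(\Phi)=a_0\in H^1(B,\Omega)$. Equivalently, $-c(\Phi)$ is the value at infinity of $\sum_{n\geq1}c_1(\HH(\C,\Phi^n))\,t^n/n$.
\end{dfi}

By the proposition, $c$ is a group homomorphism.

\begin{exa}\label{exa:class}\mbox{}
\begin{enumerate}
\item Let $\Phi$ be the tensor product with $L[d]$, for a line bundle $L$ on $B$. Then $\HH(\C,\Phi^n)=E\otimes L^n[nd]$. The case $n=0$ of the proposition shows $c_1(E)=0$. Hence $a_n=(-1)^{nd}\chi\,c_1(L)$ and $c(\Phi)=\chi\,c_1(L)$.
\item Let $\C=\Perf(X)$ for a smooth projective family $\pi:X\to B$ of dimension $d$, so that $\Se$ is the tensor product with $\omega[d]$. The class of $\HH(\C,\Se^n)$ in $K_0(B)$ is $(-1)^{nd}\sum_p(-1)^p[R\pi_*(\omega^n\otimes\Omega_\pi^p)]$. By Riemann--Roch its Chern character is $(-1)^{nd}\pi_*(\operatorname{ch}(\omega^n)\,c_d(T_\pi))$. Hence
\[
c(\Se)=\pi_*\bigl(c_1(\omega)\,c_d(T_\pi)\bigr).
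\]
On the other hand $\HH_i=\bigoplus_{p-q=i}R^q\pi_*\Omega^p_\pi$. The de Rham cohomology bundles carry connections, so their first Chern classes vanish. Together with \eqref{eq:lambda} this identifies $\lambda(\C)$ with the sum on the right of \eqref{eq:classical}.
\end{enumerate}
\end{exa}

\section{Dehn twists}\label{sec:dehn}

Fix a family $\C$, and let $LK$ be the free loop space of $K$. Evaluating $Z$ on circles gives a map
\[
H:LK\to\Perf(Y)^\simeq,\qquad \ell\mapsto Z(S^1,\ell^*\C).
\]
By \ref{z:bc}, $H$ takes the constant loop at $g\in K$ to $g^*E$.

The product framing is invariant under the rotations $R_s$, $s\in S^1$, of the circle. So there are equivalences $H(\ell)\simeq H(R_s\ell)$, natural in $\ell$ and $s$. At the base point of $LK$ they form a loop $s\mapsto\theta_s$ of automorphisms of $r^*E$. This loop is pulled back from $B$, and its class in $\pi_1\End(r^*E)$ is $\beta$.

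Let $\gamma$ be the based loop $y\mapsto f(-,y)$ in $LK$. Then $H(\gamma)$ is an automorphism of $r^*E$ which restricts to the identity on $B$. We may therefore write
\[
H(\gamma)=1+\iota,\qquad \iota:E\to E\otimes\Omega[2].
\]
The next proposition is a version of the Cartan homotopy formula \cite{Get}.

\begin{pro}\label{pro:cartan}
We have $\iota\beta-\beta\iota=\pm a(E)$ as morphisms $E[1]\to E\otimes\Omega[2]$.
\end{pro}
\begin{proof}
Naturality along $\gamma$ gives a homotopy
\begin{equation}\label{eq:nat}
H(R_s\gamma)\circ\theta_s\simeq\theta_s\circ H(\gamma)
\end{equation}
of loops, parametrized by $s$, in the endomorphisms of $r^*E$.

We identify the loop $s\mapsto R_s\gamma$ in $\Map_*(S^1,LK)$. Evaluation at $0\in S^1$ is a fibration $\Map_*(S^1,LK)\to\Map_*(S^1,K)$ whose fiber $\Map_*(S^2,K)$ is discrete. It is therefore injective on fundamental groups. It takes our loop to $(s,y)\mapsto f(s,y)$, which represents $\pm\xi\in\pi_2K$. So our loop is the translate by $\gamma$ of the image of $\pm\xi$ under the inclusion of the constant loops.

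On constant loops $H$ is $g\mapsto g^*E$, and this takes $\xi$ to $a(E)$. Hence $s\mapsto H(R_s\gamma)$ has class $\pm a(E)(1+\iota)$. This equals $\pm a(E)$, because $a(E)$ and $\iota$ both lie in the square-zero ideal. Taking classes in \eqref{eq:nat} now gives $\pm a(E)+(1+\iota)\beta=\beta(1+\iota)$.
\end{proof}

Next we let the torus and its framing vary. Let $\Fr$ be the space of framings of $T$ homotopic to $\sigma$. Let $G'$ be the group of diffeomorphisms of $T$ which restrict to a rotation of $D$. Thus $G'/G=SO(2)$.

The group $G'$ preserves $\Fr$, since each of its elements is isotopic to a linear map of determinant one. It acts on $S^2$ through $SO(2)$, fixing the base point, and $p$ is equivariant. Since $\Map_*(S^2,K)$ is discrete, $\xi$ is canonically a homotopy fixed point of $SO(2)$. Therefore $f$ is a homotopy fixed point of $G'$, and the restriction of this structure to $G$ is the evident one. We obtain a family of framed and labelled tori over the homotopy quotient $\Fr_{hG'}$, and so a homomorphism
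\[
\bar z:\pi_1(\Fr_{hG'})\to\pi_1\Gamma(Y)=H^1(B,\Omega).
\]

The space of null-homotopic maps $T\to SO(2)$ is equivalent to $SO(2)$ by evaluation at a point. Hence evaluation at the center of $D$ defines a $G'$-equivariant homotopy equivalence between $\Fr$ and $G'/G$. It follows that $\Fr_{hG'}\simeq BG$, and $\bar z$ is a homomorphism on $\pi_0G$.

\begin{pro}\label{pro:twists}
We have $\bar z(t_\partial)=\pm z(\Se)$ and $\bar z(t_a)=\pm\tr(\iota\beta)$.
\end{pro}
\begin{proof}
Rotating the framing $\sigma$ once gives a generator of $\pi_1\Fr=\pi_1(G'/G)$. Its image in $\pi_1BG$ is computed by the boundary map $\pi_1(G'/G)\to\pi_0G$, and so is $t_\partial^{\pm1}$. By \ref{z:rot}, rotating the framing amounts to acting on the label $f_\C$. By \ref{z:bc}, $\theta\cdot f_\C=f_{\theta\cdot\C}$. Since $\theta\mapsto\theta\cdot\C$ is $\Se^{\pm1}$, the first claim follows.

For the second claim, let $T_s$ be obtained from $S^1\times[0,1]$ by gluing the two ends along $R_s$. Give it the framing $(\partial_x,\partial_y)$ and the label $f_\C$. This makes sense because $f$ is constant near the ends. As $s$ runs through $S^1$, the disk $D$ and the framing on it do not move, and the monodromy of the family is $t_a^{\pm1}$. By \ref{z:tr} the value of $Z$ on $T_s$ is $\tr(\theta_s\circ H(\gamma))$. This loop has class $\tr(\beta(1+\iota))$. Now $\tr(\beta)$ lies in $\pi_1\Gamma(B)=0$, and $\tr(\beta\iota)=\tr(\iota\beta)$ by cyclicity.
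\end{proof}

\section{The class of the Serre functor}\label{sec:serre}

It remains to compute the contribution of one twist. Although $\beta$ vanishes on homology, it need not vanish in $D(B)$. The extension classes it defines are responsible for the Chern classes of the $\HH_i$.

\begin{pro}\label{pro:lambda}
We have $\tr(\iota\beta)=\pm\lambda(\C)$.
\end{pro}
\begin{proof}
Filter $E$ by $P^i=\tau_{\geq i}E$, with graded pieces $E_i=\HH_i[i]$. By Theorem~\ref{thm:deg} and Lemma~\ref{lem:lift}, $\beta$ lifts to a filtered morphism
\[
P^\bullet[1]\to P^{\bullet+2}.
\]
Since $\Omega$ is locally free, truncating $\iota$ gives a filtered morphism
\[
P^\bullet\to P^{\bullet-2}\otimes\Omega[2].
\]
Let $\beta_i:E_i[1]\to E_{i+2}$ and $\iota_i:E_i\to E_{i-2}\otimes\Omega[2]$ be their graded pieces.

Thus $\iota\beta$ and $\beta\iota$ lift to filtered morphisms $P^\bullet[1]\to P^\bullet\otimes\Omega[2]$. So does $a(E)$, by naturality, and its graded pieces are the $a(E_i)$. By Lemma~\ref{lem:lift} such lifts are unique up to homotopy. The identity of Proposition~\ref{pro:cartan} therefore holds for the lifts, and hence on graded pieces:
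\[
\iota_{i+2}\beta_i-\beta_{i-2}\iota_i=\pm a(E_i).
\]

Set $e_i=\tr(\iota_{i+2}\beta_i)$. By cyclicity, $\tr(\beta_{i-2}\iota_i)=e_{i-2}$. No sign arises here, because over $Y$ the morphism $\iota_i$ has degree zero. Taking traces and using \eqref{eq:atiyah}, we find
\[
e_i-e_{i-2}=\pm(-1)^ic_1(\HH_i),
\]
with a sign independent of $i$. Multiply by $i$ and sum over $i$. The left side gives $-2\sum_ie_i$, and by \eqref{eq:lambda} the right side gives $\pm2\lambda(\C)$. Finally $\sum_ie_i=\tr(\iota\beta)$ by Lemma~\ref{lem:add}.
\end{proof}

\begin{thm}\label{thm:main}
Let $B$ be a connected smooth projective scheme over a field of characteristic zero. Let $\C$ be a smooth and proper dg category over $B$, with Serre functor $\Se$. Then
\[
c(\Se)=12\,\lambda(\C)=12\sum_{i>0}(-1)^i\,i\,c_1(\HH_i).
\]
In other words, the series \eqref{eq:series} is rational and takes the value $-12\lambda(\C)$ at infinity.
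\end{thm}
\begin{proof}
By Propositions~\ref{pro:class}, \ref{pro:twists} and~\ref{pro:lambda}, and by \eqref{eq:twelve},
\[
c(\Se)=\pm z(\Se)=\pm\bar z(t_\partial)=\pm12\,\bar z(t_a)=\pm12\tr(\iota\beta)=\pm12\,\lambda(\C).
\]
The resulting sign is universal, so one example with $\lambda(\C)\neq0$ determines it.

Take a Kodaira fibration $\pi:X\to B$, that is, a non-isotrivial smooth family of curves over a complete complex curve \cite{Kod}. Set $\kappa_1=\pi_*(c_1(\omega)^2)$ and $\lambda_1=c_1(\pi_*\omega)$. Then $\kappa_1=12\lambda_1\neq0$. By Example~\ref{exa:class} we have $c(\Se)=-\kappa_1$ and $\lambda(\Perf(X))=-\lambda_1$. The sign is therefore positive.
\end{proof}

\begin{rem}
Hochschild homology is additive in semiorthogonal decompositions. Hence so is $c(\Se)$, although the Serre functor does not respect them. In particular $c(\Se)=0$ whenever Hochschild homology is concentrated in degree zero.
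\end{rem}

\section{Calabi--Yau categories}\label{sec:cy}

We say that a family is \emph{fractionally Calabi--Yau} if $\Se^m$ is isomorphic to the tensor product with $L[d]$, for some $m\geq1$, some $d\in\Z$ and some line bundle $L$ on $B$. If $m=1$ we call it \emph{Calabi--Yau of dimension $d$}. Many such categories are constructed in \cite{Kuz}.

\begin{cor}\label{cor:cy}
A fractionally Calabi--Yau family satisfies $\chi\,c_1(L)=12\,m\,\lambda(\C)$.
\end{cor}
\begin{proof}
By Example~\ref{exa:class}, the left side is $c(\Se^m)=m\,c(\Se)$.
\end{proof}

For instance, if Hochschild homology is concentrated in degree zero and is nonzero, then $c_1(L)=0$. For Enriques surfaces this recovers the fact that the Hodge bundle is numerically trivial on complete families, which also follows from \cite{Bor}.

Call a Calabi--Yau family \emph{strict} if the Hochschild cohomology of each fiber is one-dimensional in degree $0$ and vanishes in degree $1$ and in negative degrees. The fibers of a strict family of dimension two are what we have called noncommutative K3 surfaces.

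\begin{cor}\label{cor:noether}
Let $\C$ be a strict Calabi--Yau family of dimension $d$.
\begin{enumerate}
\item If $d=2$, then $(\chi-24)\,c_1(L)=0$. Thus if $c_1(L)\neq0$, every fiber has the Hochschild homology of a K3 surface, of dimensions $1,22,1$ in degrees $-2,0,2$.
\item If $d=3$, then $(\chi+36)\,c_1(L)+12\,c_1(\HH_1)=0$.
\end{enumerate}
\end{cor}
\begin{proof}
The complex $E$ is the complex of natural transformations from the identity to $\Se$. Hence $\HH_i\cong\HH^{d-i}\otimes L$, where $\HH^*$ denotes Hochschild cohomology. These sheaves are locally free, so they commute with passage to fibers. Strictness gives $\HH_d\cong L$, $\HH_{d-1}=0$, and $\HH_i=0$ for $i>d$. Therefore
\[
\lambda(\C)=2\,c_1(L)\quad\text{if }d=2,\qquad
\lambda(\C)=-3\,c_1(L)-c_1(\HH_1)\quad\text{if }d=3 .
\]
Now apply Corollary~\ref{cor:cy}, and use $\HH_{-i}\cong\HH_i^\vee$ for the last statement in (1).
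\end{proof}

\begin{rem}
Suppose in (1) that $\C$ is a $B$-linear admissible subcategory of a smooth projective family of complex varieties. Then $L$ is the top Hodge bundle of a polarizable variation of Hodge structure \cite[section~5]{Per}. By Griffiths' curvature theorem, $c_1(L)\neq0$ as soon as the period map is not constant. So such a category with $\chi\neq24$, if one exists, has constant periods in every complete family of this kind.
\end{rem}

\appendix
\section{Postnikov filtrations}\label{sec:app}

\begin{lem}\label{lem:lift}
Let $M,N\in\Perf(B)$. A morphism $M\to N$ lifts to a filtered morphism $\tau_{\geq\bullet}M\to\tau_{\geq\bullet+1}N$ if and only if it vanishes on homology sheaves. The lift is then unique up to homotopy.
\end{lem}
\begin{proof}
For a filtered object $Q^\bullet$, the space of filtered morphisms $\tau_{\geq\bullet}M\to Q^\bullet$ is the homotopy equalizer of two maps
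\[
\prod_i\Map(\tau_{\geq i}M,Q^i)\rightrightarrows\prod_i\Map(\tau_{\geq i+1}M,Q^i).
\]
For $Q^i=\tau_{<i}N$ both products are contractible. Hence filtered morphisms $\tau_{\geq\bullet}M\to\tau_{\geq\bullet}N$ are the same as filtered morphisms to the constant object $N$, that is, as morphisms $M\to N$.

For $Q^i=H_i(N)[i]$, the cofiber of $\tau_{\geq i+1}N\to\tau_{\geq i}N$, the second product is contractible. The first is the discrete set $\prod_i\Hom(H_iM,H_iN)$. We thus have a fiber sequence
\[
\Map(\tau_{\geq\bullet}M,\tau_{\geq\bullet+1}N)\to\Map(M,N)\to\prod_i\Hom(H_iM,H_iN)
\]
with discrete base, and both claims follow.
\end{proof}

\end{document}
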